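\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Semipositivity for log canonical families]{On semipositivity for log canonical families in positive characteristic}
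\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the relative log canonical divisor of a family over a curve in characteristic $p>0$ is nef, provided that it is relatively nef and one fiber is semi-log canonical. The dimension is arbitrary, and we assume neither $F$-purity nor resolution of singularities. We then show that the CM line bundle polarizes proper moduli spaces of stable varieties, with inseparable nodes excluded when $p=2$. We also show that a family of log Fano pairs with a K-semistable fiber has nonnegative CM degree.
\end{abstract}

\maketitle

\section{Introduction}

J.~Koll\'ar showed that the projectivity of a complete moduli space can be deduced from semipositivity properties of the families that it parametrizes \cite{Kol90}. For stable varieties in characteristic zero, the necessary semipositivity comes from Hodge theory. The program was completed by Fujino \cite{Fuj18} and Kov\'acs--Patakfalvi \cite{KP17}, and Patakfalvi--Xu proved that the CM line bundle is a polarization \cite{PX17}. The most basic statement of this kind is that $K_{X/T}+\Delta$ is nef for a stable family $(X,\Delta)\to T$ over a curve.

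In characteristic $p>0$, some condition on the fibers is needed, as Raynaud's fibrations in cuspidal curves show \cite{Ray78}. Patakfalvi proved semipositivity when the fibers are sharply $F$-pure and the index is prime to $p$ \cite{Pat14}. However, stable varieties need not be $F$-pure: the cone over a supersingular elliptic curve is already log canonical without being $F$-pure. For stable surfaces and $p>5$, Patakfalvi removed this hypothesis and proved that proper subspaces of the moduli space are projective \cite{Pat17}. For log canonical fibers and $p>2$, Benozzo proved that the moduli part, a refinement of $K_{X/T}+\Delta$, is nef on a birational model \cite{Ben23}. Her theorem assumes the minimal model program, inversion of adjunction and log resolutions, and is unconditional for threefolds when $p>5$.

We prove the nefness of $K_{X/T}+\Delta$ in all dimensions and all positive characteristics. Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

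\begin{theoremA}[Theorem \ref{thm.nef}]
Let $f\colon X\to T$ be a flat projective morphism to a smooth projective curve, where $(X,\Delta)$ is a demi-normal pair with $\Delta\geq0$ and $K_X+\Delta$ is $\bQ$-Cartier. Suppose that one closed fiber, or the geometric generic fiber, of $(X,\Delta)$ is semi-log canonical. If $K_{X/T}+\Delta$ is $f$-nef, then it is nef.
\end{theoremA}

Our main application is to moduli.

\begin{theoremB}[Theorem \ref{thm.ample}]
Let $f\colon X\to S$ be a family of stable varieties over a proper algebraic space over $k$. If $p=2$, assume that the geometric fibers have normal crossings in codimension one. Then the CM line bundle of $f$ is nef. If every closed fiber has finitely many automorphisms and is isomorphic to only finitely many other fibers, then the CM line bundle is ample. In particular, $S$ is then projective.
\end{theoremB}

\begin{remark}
By the usual passage to a finite cover carrying a family \cite[Section 2]{Kol90}, Theorem B shows that every proper coarse moduli space of such varieties is projective. We prove nothing about properness itself. Nor do we prove that the bundles $f_*\omega_{X/S}^{[m]}$ are nef, which is the input to Koll\'ar's method. We show instead that one of them becomes nef after a twist by a fixed power of the CM line bundle, and this is enough.
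\end{remark}

The same method applies to Fano fibers. In characteristic zero, the next statement goes back to Codogni--Patakfalvi \cite{CP21}; see also \cite{XZ20}.

\begin{theoremC}[Theorem \ref{thm.fano}]
Let $f\colon(X,\Delta)\to T$ be a family of normal pairs of dimension $n$ over a smooth projective curve, with $-(K_{X/T}+\Delta)$ relatively ample. If one closed fiber has stability threshold $\delta\geq1$, then the CM degree $-(-K_{X/T}-\Delta)^{n+1}$ is nonnegative.
\end{theoremC}

Arguments based on $F$-purity use the surjectivity of the trace of Frobenius. We use the trace differently. It has been known since Hara--Watanabe \cite{HW02} that the behavior of a $p^{-e}$-linear map along a valuation reflects the log discrepancy of that valuation; see \cite{Can17}. We start from a filtration on the section ring of a fiber, which is a Frobenius-stabilized form of the Harder--Narasimhan filtration used by Xu--Zhuang \cite{XZ20}. The trace preserves this filtration, and we enlarge it to a real valuation that the trace still preserves. If $K_{X/T}+\Delta$ is not nef, this valuation has negative log discrepancy. To reach a contradiction, we show that real valuations can be approximated by divisorial ones with control on the log discrepancy, without resolving singularities.

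\section{Log discrepancies of real valuations}

Valuations are real-valued and trivial on $k$, and $q$ always denotes $p^e$. Let $K$ be a function field of dimension $n\geq1$ over $k$. A \emph{logarithmic form} is a nonzero form $\eta=\dlog g_1\wedge\cdots\wedge\dlog g_n$ with $g_i\in K^\times$. For a nonzero $\varpi\in\Omega^n_{K/k}$ and a valuation $w$ of $K$, set
\[
A_w(\varpi)=\sup\{w(\varpi/\eta) : \eta \text{ is a logarithmic form}\}.
\]
If $E$ is a prime divisor on a normal model of $K$, then every logarithmic form has at most a simple pole along $E$, and some logarithmic form has a pole. Hence $A_{\ord_E}(\varpi)=\ord_E(\varpi)+1$. This definition is modeled on Temkin's K\"ahler seminorm \cite{Tem16}, and on the formula of Cascini--Musta\c{t}\u{a}--Schwede that underlies \cite{Can17}. Canton compares his log discrepancy with the usual one assuming log resolutions. We need the following unconditional statement. Its proof obtains a divisor from a family of arcs, as in \cite{ELM04}.

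\begin{proposition}\label{prop.approx}
Suppose that $w$ is nontrivial and $A_w(\varpi)<\infty$. Given a finite set $H\subseteq K^\times$ and $\varepsilon>0$, there is a positive multiple $w'$ of a divisorial valuation such that
\[
A_{w'}(\varpi)\leq A_w(\varpi)+\varepsilon \quad\text{and}\quad |w'(h)-w(h)|<\varepsilon \text{ for all } h\in H.
\]
Moreover, $w'(h)\geq0$ for every $h\in H$ with $w(h)\geq0$.
\end{proposition}

\begin{proof}
After rescaling, we may fix $\pi\in K$ with $w(\pi)=1$. Choose $\delta>0$ such that $\rho=np\delta$ satisfies $3n\rho<\varepsilon/2$. Choose $\eta=\dlog g_1\wedge\cdots\wedge\dlog g_n$ such that $J=\varpi/\eta$ satisfies $w(J)\geq A_w(\varpi)-\delta$. The $g_i$ form a separating transcendence basis, and hence a $p$-basis, of $K$.

\smallskip
\emph{Step 1: Taylor coefficients.} Let $\theta_i=g_i\,\partial/\partial g_i$. Replacing $g_i$ by $h$ multiplies $\eta$ by $\theta_i(h)/h$. The choice of $\eta$ therefore gives $w(\theta_ih)\geq w(h)-\delta$ for all $h\in K$.

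Write $h=\sum h_\alpha^qg^\alpha$, where $0\leq\alpha_i<q$. For $q=p$, the projection onto the term indexed by $\alpha$ is $\prod_i(1-(\theta_i-\alpha_i)^{p-1})$, so it lowers $w$ by at most $n(p-1)\delta$. Applying this repeatedly to the $h_\alpha$ gives, for every $q$,
\[
w(h_\alpha^qg^\alpha)\geq w(h)-n(q-1)\delta .
\]
Let $\tau\colon K\to K[[y_1,\dots,y_n]]$ be the $k$-algebra map that is the identity modulo $(y)$ and sends $g_i$ to $G_i=g_i(1+y_i)$. Write $\tau(h)=\sum h^{(\beta)}y^\beta$. If $q>|\beta|$, then $h^{(\beta)}=\sum_\alpha\binom{\alpha}{\beta}h_\alpha^qg^\alpha$. For $\beta\neq0$ we may take $q\leq p|\beta|$, so
\begin{equation}\label{eq.taylor}
w(h^{(\beta)})\geq w(h)-\rho|\beta| .
\end{equation}

\emph{Step 2: Truncation.} Write $K=k(g)(z)$ with $z\neq 0$. Let $P\in k[U_1,\dots,U_n,V]$ be irreducible with $P(g,z)=0$, so that $P_V(g,z)\neq0$. Fix a finite set $\mathcal{Q}\ni P_V$ of polynomials not vanishing at $(g,z)$, such that each element of $H\cup\{J,\pi\}$ is a quotient of two of the $Q(g,z)$ with $Q\in\mathcal{Q}$.

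Set $W(\sum b_\beta y^\beta)=\inf_\beta(w(b_\beta)+2\rho|\beta|)$, and let $z_N$ be the part of $\tau(z)$ of degree less than $N$. By \eqref{eq.taylor},
\[
W(\tau(h)-h)\geq w(h)+\rho \quad\text{and}\quad W(\tau(z)-z_N)\geq w(z)+\rho N .
\]
Hence there is $C>0$, independent of $N$, such that for $N\gg0$:
\begin{enumerate}
\item[(a)] for $Q\in\mathcal{Q}\cup\{P\}$, each coefficient of $Q(G,z_N+V)$, as a polynomial in $V$, has $W>-C$;
\item[(b)] $W(P(G,z_N))>4C$;
\item[(c)] for $Q\in\mathcal{Q}$, we have $|w(Q(g,z))|<C$ and $W(Q(G,z_N)-Q(g,z))>w(Q(g,z))$.
\end{enumerate}
Fix such an $N$. These conditions are finitely many strict inequalities among the values of $w$ on a finite set $B\subseteq K^\times$. Enlarge $B$ to contain $H$, $J$, $\pi$, the $g_i$ and the nonzero coefficients of $z_N$. Let $U$ be an affine model of $K$ on which the elements of $B$ are units.

\smallskip
\emph{Step 3: An arc.} Fix a large integer $D$, and for $b\in B$ choose integers $a_b<Dw(b)<a_b'$ with $a_b'-a_b\leq2$. The elements $\pi$, $b^D\pi^{-a_b}$ and $\pi^{a_b'}b^{-D}$ have positive value. Choose a finitely generated subalgebra of the valuation ring, with fraction field $K$, that contains these elements and all $b\in B$ with $w(b)\geq0$. In its spectrum, choose a curve that meets $U$ and passes through a closed point in the closure of the center of $w$.

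Normalizing, we get a smooth curve $\Gamma$, a point $o\in\Gamma$ and a homomorphism $\cO(U)\to k(\Gamma)$, written $b\mapsto\bar b$. For $b\in B$, the number $\ord_o(\bar b)/\ord_o(\bar\pi)$ is within $2/D$ of $w(b)$, and is nonnegative if $w(b)\geq 0$. After passing to a ramified cover of $\Gamma$, there is an integer $\ell$ with $2\rho\leq\ell/\ord_o(\bar\pi)\leq3\rho$.

\smallskip
\emph{Step 4: The divisor.} Let $x$ be a local parameter at $o$. Give $\mathbb{F}=k(s_1,\dots,s_n)((x))$ the valuation $w'=\ord_x/\ord_o(\bar\pi)$. Extend $b\mapsto\bar b$ to a map $\cO(U)[y]\to\mathbb{F}$ by $y_i\mapsto x^\ell s_i$. If $D$ is large, then (a)--(c) hold for the images, with $w'$ in place of $W$ and $w$.

Write $P(\bar G,\bar z_N+V)=\sum a_iV^i$. Then $w'(a_0)>4C$, $w'(a_1)<C$, and $w'(a_i)>-C$ for all $i$. By Hensel's lemma, this polynomial has a root $\zeta\in\mathbb{F}$ with $w'(\zeta)>3C$. By (a) and (c),
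\[
w'\bigl(Q(\bar G,\bar z_N+\zeta)\bigr)=w'\bigl(\overline{Q(g,z)}\bigr)\qquad(Q\in\mathcal{Q}).
\]
The $\bar G_i=\bar g_i(1+x^\ell s_i)$ are algebraically independent over $k$. So $g_i\mapsto\bar G_i$ and $z\mapsto\bar z_N+\zeta$ define an embedding $K\subseteq\mathbb{F}$, under which $w'(h)=w'(\bar h)$ for $h\in H\cup\{J,\pi\}$. For large $D$, this gives the assertions about $H$, as well as $w'(J)\leq w(J)+\varepsilon/2$.

The field $K$ lies in $k(\Gamma)(s_1,\dots,s_n,\zeta)$, which has dimension $n+1$ and residue field $k(s_1,\dots,s_n)$. By Abhyankar's inequality, the residue field of $w'|_K$ has dimension at least $n-1$. Since $w'(\pi)=1$, the valuation $w'|_K$ is a multiple of a divisorial one \cite[Lemma 2.45]{KM98}.

Finally, the derivations $\partial/\partial s_i$ of $\mathbb{F}$ do not decrease $w'$. Evaluating any logarithmic form $\eta'$ on them therefore gives an element of nonnegative value. Evaluating $\eta$ gives $\prod_ix^\ell/(1+x^\ell s_i)$, whose value is at most $3n\rho$. Thus $w'(\eta/\eta')\leq3n\rho$, and
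\[
A_{w'}(\varpi)\leq w'(J)+3n\rho\leq A_w(\varpi)+\varepsilon. \qedhere
\]
\end{proof}

We now fix the families that we will study.

\begin{setup}\label{setup.family}
Let $f\colon X\to T$ be a flat projective morphism to a smooth connected projective curve. Assume that $X$ is reduced, of pure dimension $n+1\geq2$, $S_2$, and Gorenstein in codimension one. Write $\omega=\omega_{X/T}$, and $\omega^{[j]}$ for its reflexive powers.

Let $\Delta\geq0$ be a $\bQ$-divisor such that $X$ is regular at the generic points of its support. Suppose that $\cL=\cO_X(r(K_{X/T}+\Delta))$ is invertible for some $r>0$, and let $\iota\colon\omega^{[r]}\to\cL$ be the inclusion. Finally, fix a closed point $t\in T$ such that $X_t$ is reduced and has no component in the support of $\Delta$.
\end{setup}

At the generic points of $X_t$, the morphism $f$ is smooth and $\iota$ is an isomorphism. For each component $Z$ of $X_t$, the map $\iota$ therefore identifies the pullback of $\cL$ to the normalization $Z^\nu$ with $\cO(r(K_{Z^\nu}+\Delta_Z))$, for a unique $\bQ$-divisor $\Delta_Z$. We say that \emph{the fiber over $t$ is log canonical} if all the pairs $(Z^\nu,\Delta_Z)$ are. By definition, this holds if $(X_t,\Delta_t)$ is semi-log canonical.

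Let $w$ be a valuation of $k(Z)$. For a rational section $s$ of a line bundle on $Z$, let $w(s)$ be the value of $s$ divided by a local generator at the center of $w$. Define
\[
A(w)=\sup\Bigl\{-\tfrac1r\,w\bigl(\iota(\eta^{r})\bigr) : \eta \text{ is a logarithmic form on } Z\Bigr\}.
\]

\begin{corollary}\label{cor.lc}
If $D$ is an effective $\bQ$-Cartier $\bQ$-divisor and $(Z^\nu,\Delta_Z+D)$ is log canonical, then $A(w)\geq w(D)$ for every valuation $w$ of $k(Z)$.
\end{corollary}

\begin{proof}
We may assume that $w$ is nontrivial and $A(w)<\infty$. Choose an affine neighborhood of its center in $Z^\nu$ on which $\cL$ has a generator $\sigma$ and a multiple of $D$ has an equation $h$. Fix a nonzero top form $\varpi$, and write $\iota(\varpi^r)=u\sigma$. For every valuation $w'$ centered on this neighborhood,
\[
A(w')=A_{w'}(\varpi)-w'(u)/r .
\]
In particular, $A(\ord_E)$ is the usual log discrepancy of $E$, so the assertion holds for multiples of divisorial valuations. Now apply Proposition \ref{prop.approx}, with $H$ consisting of $u$, $h$ and generators of the coordinate ring, and let $\varepsilon\to0$.
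\end{proof}

\section{Valuations preserved by the trace of Frobenius}

\subsection{Order functions}
Let $R$ be a graded ring of characteristic $p$. All elements of $R$ considered below are homogeneous. An \emph{order function} is a function $\nu$ on homogeneous elements, with values in $\bR\cup\{\infty\}$, such that $\nu(0)=\infty$, $\nu(1)=0$, and
\[
\nu(gh)\geq\nu(g)+\nu(h),\qquad \nu(g+h)\geq\min\{\nu(g),\nu(h)\}\ \text{ if } \deg g=\deg h .
\]
It is \emph{multiplicative} if the first inequality is always an equality. Set
\[
\hat\nu(h)=\lim_i\nu(h^i)/i=\sup_i\nu(h^i)/i .
\]
If $\sigma<\hat\nu(h)$, there is a constant $C$ with $\nu(h^i)\geq i\sigma-C$ for all $i\geq0$. This and the binomial theorem show that $\hat\nu$ is an order function. It satisfies $\hat\nu(h^i)=i\hat\nu(h)$.

A \emph{$q^{-1}$-linear operator} is an additive map $\phi\colon R\to R$ that preserves homogeneity and satisfies $\phi(g^qh)=g\phi(h)$. For $\delta\in\bR$, we consider the condition
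\begin{equation}\label{eq.stable}
\nu(\phi(h))\geq\nu(h)/q-\delta\quad\text{for all } h .
\end{equation}
The next proof combines the conductor argument that extends a Frobenius splitting to the normalization (see \cite{BK05}) with Berkovich's method of producing multiplicative seminorms \cite[Chapter 1]{Ber90}.

\begin{lemma}\label{lem.zorn}
Suppose that $\hat\nu(c)<\infty$. Then there is a multiplicative order function $v\geq\nu$ with $v(c)=\hat\nu(c)$ that satisfies \eqref{eq.stable} for every pair $(\phi,\delta)$ for which $\nu$ does.
\end{lemma}

\begin{proof}
We first show that \eqref{eq.stable} passes to $\hat\nu$. Fix $h$ and a real number $\sigma<\hat\nu(h)$, and set $\sigma'=\sigma/q-\delta$. Call a pair $(b,a)$, with $b\in R$ and $a\in\bR$, \emph{good} if $\nu(bh^i)\geq a+i\sigma$ for all $i\geq0$. Then $(1,-C)$ is good for some $C$. If $(b,a)$ is good, then $\nu(b)\geq a$, and so
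\[
\nu\bigl(b\phi(h)h^i\bigr)=\nu\bigl(\phi(b^{q-1}\cdot bh^{qi+1})\bigr)\geq\frac{(q-1)a+a+(qi+1)\sigma}{q}-\delta=a+\sigma'+i\sigma .
\]
Thus $(b\phi(h),a+\sigma')$ is good. By induction, $\nu(\phi(h)^j)\geq j\sigma'-C$ for all $j$. Hence $\hat\nu(\phi(h))\geq\sigma'$, as required.

Next, let $\mu$ be an order function with $\mu(h^i)=i\mu(h)$ for all $h$ and $i\geq 1$. If $\mu(g)<\infty$, define
\[
\mu_g(h)=\lim_{i\to\infty}\bigl(\mu(hg^i)-i\mu(g)\bigr).
\]
The sequence is nondecreasing. The limit is an order function with $\mu_g\geq\mu$, $\mu_g(h^i)=i\mu_g(h)$ and $\mu_g(gh)=\mu(g)+\mu_g(h)$. Since $\phi(h)g^i=\phi(hg^{qi})$, condition \eqref{eq.stable} passes from $\mu$ to $\mu_g$.

Consider the order functions $\mu\geq\hat\nu$ that satisfy $\mu(h^i)=i\mu(h)$, $\mu(ch)=\hat\nu(c)+\mu(h)$, and all the given instances of \eqref{eq.stable}. This set contains $(\hat\nu)_c$. It is closed under suprema of chains and under $\mu\mapsto\mu_g$. A maximal element $v$ satisfies $v_g=v$ whenever $v(g)<\infty$, so it is multiplicative.
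\end{proof}

\subsection{The order function of a family}
We adopt Setup \ref{setup.family}. Let $F$ be the absolute Frobenius of $T$, let $X_e=X\times_{T,F^e}T$, and let $F^e_{X/T}\colon X\to X_e$ be the relative Frobenius. The projection $X_e\to X$ is finite and flat with Gorenstein fibers, so $X_e$ is $S_2$ and Gorenstein in codimension one. Twisting the trace of $F^e_{X/T}$ on the Gorenstein locus and extending, we obtain $\cO_{X_e}$-linear maps
\begin{equation}\label{eq.trace}
(F^e_{X/T})_*\,\omega^{[1+qj]}\longrightarrow\omega_{X_e/T}^{[1+j]}\qquad(j\in\mathbb{Z}).
\end{equation}
On the smooth locus of $f$, the trace restricts on each closed fiber to the $e$-th iterate $\mathsf{C}^e$ of the Cartier operator. Recall that $\mathsf{C}$ fixes logarithmic forms.

\begin{setup}\label{setup.polarized}
In the context of Setup \ref{setup.family}, let $M$ be an $f$-ample line bundle. Let $\kappa\in\bQ$ be such that $\kappa M-(K_{X/T}+\Delta)$ is semiample. Replacing $r$ by a multiple if necessary, assume that $u=r\kappa$ is an integer and that $M^u\otimes\cL^{-1}$ is globally generated.

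Fix a closed point $t_0\neq t$. Choose integers $l,\beta\geq0$ and sections
\[
\gamma_0\in H^0(X,M^u\otimes\cL^{-1}),\qquad \xi\in H^0\bigl(X,\omega\otimes M^l(\beta f^*t_0)\bigr)
\]
that do not vanish at the generic points of $X_t$. Let $X_t^\circ\subseteq X_t$ be a dense open set on which $f$ is smooth and $\iota$, $\gamma_0$ and $\xi$ are invertible.
\end{setup}

Set $\cE_m=f_*M^m$ and $R_m=\cE_m\otimes k(t)$. Then $R_m\subseteq H^0(X_t,M^m)$, with equality for $m\gg0$, and $R=\bigoplus_mR_m$ is a reduced graded ring. As $k$ is perfect, $s\mapsto s\otimes1$ is a bijection from $R_m$ to the fiber of $F^{e*}\cE_m$ at $t$. For $s\in R_m$, define
\[
\nu(s)=\sup\bigl\{a/p^e : s\otimes1\text{ is the value at $t$ of a global section of }(F^{e*}\cE_m)(-at_0)\bigr\},
\]
where $e\geq0$ and $a\in\mathbb{Z}$.

\begin{lemma}\label{lem.order}
The function $\nu$ is an order function, and it has the following properties.
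\begin{enumerate}
\item If $s\in R_m$ and $\nu(s)>\sigma$, then there are $q$ and $a>q\sigma$ such that $s^q$ lifts to a global section of $M^{qm}(-af^*t_0)$.
\item There is a constant $C$ such that $\nu(s)\leq Cm$ for all nonzero $s\in R_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply the $\cO_T$-linear map $F^{e*}\cE_m\to\cE_{qm}$ given by $s\otimes b\mapsto bs^q$. If $s\neq0$, the resulting lift is nonzero on some component $X'$ of $X$. For a fixed ample divisor $H$, we then have $(qmM-af^*t_0)\cdot H^n\cdot X'\geq0$. This gives (2), and in particular $\nu(1)=0$.

Pulling back by $F$ replaces $(e,a)$ with $(e+1,pa)$. Any two lifts may thus be taken at the same level $e$, where they can be added or multiplied. Hence $\nu$ is an order function.
\end{proof}

Call an element $c\in R$ of positive degree \emph{admissible} if its nonvanishing locus is a nonempty subset of $X_t^\circ$ contained in a single component $Z$ of $X_t$. By Lemma \ref{lem.order}(2), such an element has $\hat\nu(c)<\infty$.

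\begin{theorem}\label{thm.key}
In the context of Setup \ref{setup.polarized}, let $c$ be admissible, with component $Z$. Then there are a valuation $w$ of $k(Z)$ and a real number $\alpha$ such that:
\begin{enumerate}
\item $\nu(s)\leq w(s)+m\alpha$ for all $s\in R_m$ that do not vanish on $Z$;
\item $\alpha\deg c\leq\hat\nu(c)$;
\item $A(w)\leq\kappa\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $e\geq1$, write $q-1=ra-b$ with $0\leq b<r$, and set $j=ua+lb$. For $\gamma\in H^0(X,M^u\otimes\cL^{-1})$, the product $\gamma\iota$ is a section of $\omega^{[-r]}\otimes M^u$. Hence
\[
\chi=(\gamma\iota)^a\xi^b\in H^0\bigl(X,\omega^{[1-q]}\otimes M^j(b\beta f^*t_0)\bigr).
\]
Multiplying by $\chi$ and applying the trace $(F^e_{X/T})_*\omega^{[1-q]}\to\cO_{X_e}$ gives $\cO_T$-linear maps
\begin{equation}\label{eq.bundlemap}
\cE_{qm-j}(-b\beta t_0)\longrightarrow F^{e*}\cE_m .
\end{equation}
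Their fibers at $t$ are maps $R_{qm-j}\to R_m$. Extended by zero in the remaining degrees, these form a $q^{-1}$-linear operator $\phi_{e,\gamma}$ on $R$. On each component of $X_t$ it is given by
\begin{equation}\label{eq.cartier}
\phi_{e,\gamma}(h)=\mathsf{C}^e(h\chi\eta^q)/\eta,
\end{equation}
where $\eta$ is any nonzero rational top form and $\mathsf{C}^e$ is twisted by $M^m$.

Now pull back \eqref{eq.bundlemap} by $F^{e'}$. It carries sections of $(F^{e'*}\cE_{qm-j})(-a't_0)$ to sections of $(F^{(e+e')*}\cE_m)(-(a'-p^{e'}b\beta)t_0)$. Therefore
\begin{equation}\label{eq.familystable}
\nu(\phi_{e,\gamma}(h))\geq\frac{\nu(h)-r\beta}{q}.
\end{equation}
Let $v$ be given by Lemma \ref{lem.zorn}. It satisfies \eqref{eq.familystable} for all $e$ and $\gamma$.

We claim that $v(s)<\infty$ exactly when $s$ does not vanish on $Z$. The elements of infinite value span a homogeneous prime ideal that does not contain $c$ and is preserved by $\phi_{1,\gamma_0}$. It defines a prime ideal $I$ on the smooth affine variety $Y=\{c\neq0\}\subseteq Z$. On $Y$, the operator $\phi_{1,\gamma_0}$ is the trace premultiplied by an invertible section, so it locally generates all $p^{-1}$-linear maps. Since the Frobenius pushforward of $\cO_Y$ is locally free, it follows that $I\subseteq I^{[p]}$. Hence $I=0$, which proves the claim.

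By multiplicativity, $v$ extends to rational sections of all powers of $M$ on $Z$, and \eqref{eq.familystable} still holds there. In degree zero, $v$ is a valuation $w$ of $k(Z)$. The difference $v(s)-w(s)$ is additive in $s$ and vanishes in degree zero, so it equals $\alpha\deg s$ for some $\alpha\in\bR$. Now (1) follows from $v\geq\nu$, and (2) follows from $v(c)=\hat\nu(c)$ and $w(c)\geq0$.

For (3), choose $\gamma$ that does not vanish at the center of $w$. Let $\eta$ be a logarithmic form on $Z$, and set
\[
h=\eta^{1-q}/\chi=\bigl(\gamma\iota(\eta^r)\bigr)^{-a}(\xi/\eta)^{-b},
\]
a rational section of $M^{-j}$. By \eqref{eq.cartier}, $\phi_{e,\gamma}(h)=\mathsf{C}^e(\eta)/\eta=1$. Hence \eqref{eq.familystable} gives $v(h)\leq r\beta$, that is,
\[
-a\,w\bigl(\iota(\eta^r)\bigr)-b\,w(\xi/\eta)-j\alpha\leq r\beta .
\]
Divide by $q$ and let $e\to\infty$. As $a/q\to1/r$, $b/q\to0$ and $j/q\to\kappa$, we obtain $-\frac1rw(\iota(\eta^r))\leq\kappa\alpha$. Taking the supremum over $\eta$ proves (3).
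\end{proof}

\section{Positivity over a curve}

In this section we apply Theorem \ref{thm.key}, first with $\kappa>0$ and then with $\kappa<0$. We use Mumford's intersection theory for Weil divisors on a normal projective surface \cite{Mum61}. It is bilinear and extends the usual theory for Cartier divisors. Distinct curves have nonnegative intersection number, and positive local intersection number at each common point.

\begin{theorem}\label{thm.nef}
In the context of Setup \ref{setup.family}, suppose that the fiber over $t$ is log canonical and that $K_{X/T}+\Delta$ is $f$-nef. Then $K_{X/T}+\Delta$ is nef.
\end{theorem}

This also covers the case of the geometric generic fiber in Theorem A. Indeed, that fiber becomes a closed fiber after extending $k$ to an algebraic closure of $k(T)$.

\begin{proof}
Let $H$ be an ample $\bQ$-divisor, and let $M$ be a positive Cartier multiple of $K_{X/T}+\Delta+H$. As $H$ can be arbitrarily small, it suffices to show that $M$ is nef. We are in Setup \ref{setup.polarized}, with $\kappa>0$.

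Suppose that $M\cdot C<0$ for an irreducible curve $C$. Since $M$ is $f$-ample, $C$ dominates $T$. Choose a rational $\mu>0$ such that $D=M+\mu f^*t_0$ has $D\cdot C<0$. We will find an admissible element on which $\hat\nu$ is negative.

Intersect $X$ with $n-1$ general members of a linear system whose base locus is $C$. The intersection meets $X_t$ in dimension at most one, and meets $X_t\setminus X_t^\circ$ in a finite set. A component containing $C$ is therefore a surface. Let $\Sigma$ be its normalization, let $C'\subseteq\Sigma$ be a curve over $C$, and let $x\in C'$ be a point over $t$. Let $\Gamma$ be a component of the fiber of $\Sigma\to T$ through $x$. The image of $\Gamma$ in $X_t$ is a curve that meets $X_t^\circ$.

For $s\in R$ not vanishing identically on $\Gamma$, let $i(s)$ be the length of $\cO_{\Gamma,x}/(s)$. This is additive on products. We claim that there is $\varepsilon>0$ such that, for all such $s$ of positive degree $m$,
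\begin{equation}\label{eq.vanishing}
\nu(s)>-\mu m\quad\Longrightarrow\quad i(s)\geq\varepsilon m .
\end{equation}
Indeed, by Lemma \ref{lem.order}(1), some $s^q$ lifts to a section of $M^{qm}(-af^*t_0)$ with $a>-q\mu m$. On $\Sigma$, this section defines an effective Cartier divisor $B$ that does not contain $\Gamma$. If $C'$ has coefficient $d$ in $B$, then
\[
d\,(C')^2\leq B\cdot C'\leq qm\,D\cdot C'<0 .
\]
It follows that $(C')^2<0$ and $d\geq qm\,(D\cdot C')/(C')^2$. Since $q\,i(s)=(B\cdot\Gamma)_x\geq d\,(C'\cdot\Gamma)_x$, the claim follows.

Choose an admissible $c_0$ that does not vanish identically on $\Gamma$. Choose $s_0\in R$ of positive degree that does not vanish at the image of $x$. Then $c=c_0s_0^N$ is admissible, and $i(c)=i(c_0)<\varepsilon\deg c$ for $N\gg0$. Applying \eqref{eq.vanishing} to the powers of $c$ gives $\hat\nu(c)\leq-\mu\deg c$.

Theorem \ref{thm.key} now provides a valuation $w$ with $A(w)\leq\kappa\alpha\leq-\kappa\mu<0$. This contradicts Corollary \ref{cor.lc}.
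\end{proof}

We now turn to Fano fibers. Suppose that $X_t$ is normal and connected, and that $\cL^{-1}$ is $f$-ample. Given a basis $s_1,\dots,s_{N_m}$ of $H^0(X_t,\cL^{-m})$, the divisor
\[
\frac{1}{rmN_m}\sum_i\operatorname{div}(s_i)
\]
is said to be of \emph{$m$-basis type}. Let $\delta_m$ be the infimum of the log canonical thresholds of such divisors with respect to $(X_t,\Delta_t)$. Following \cite{FO18}, the \emph{stability threshold} is $\delta=\limsup_m\delta_m$. In characteristic zero, $\delta\geq1$ is equivalent to K-semistability \cite{FO18,BJ20}.

\begin{theorem}\label{thm.fano}
In the context of Setup \ref{setup.family}, suppose that $-(K_{X/T}+\Delta)$ is $f$-ample, that $X_t$ is normal and connected, and that $\delta\geq1$. Then $(-K_{X/T}-\Delta)^{n+1}\leq0$.
\end{theorem}

\begin{proof}
Take $M=\cL^{-1}$ and $\kappa=-1/r$. For any admissible $c$, Theorem \ref{thm.key} gives $w$ and $\alpha$ with $\alpha\leq-rA(w)$. In particular $A(w)<\infty$, and $A(w)\geq0$ by Corollary \ref{cor.lc}.

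Let $g$ be the genus of $T$, and let $m\gg0$. A vector bundle on $T$ whose minimal slope is at least $2g$ is globally generated. Hence a basis $(s_i)$ of $R_m$ adapted to the Harder--Narasimhan filtration of $\cE_m$ satisfies
\[
\sum_i\nu(s_i)\geq\deg\cE_m-(2g+1)N_m .
\]
Let $D_m$ be the corresponding divisor of $m$-basis type. If $\delta_m>0$, then Corollary \ref{cor.lc} gives $w(D_m)\leq A(w)/\delta_m$. By Theorem \ref{thm.key}(1),
\[
\frac{\deg\cE_m}{mN_m}-\frac{2g+1}{m}\leq r\,w(D_m)+\alpha\leq rA(w)\Bigl(\frac1{\delta_m}-1\Bigr).
\]
By Riemann--Roch, the left side tends to $M^{n+1}/\bigl((n+1)(M|_{X_t})^n\bigr)$. Along a subsequence with $\delta_m\to\delta$, the right side has a nonpositive limit.
\end{proof}

\section{The CM line bundle of a stable family}

\begin{setup}\label{setup.stable}
Let $S$ be a connected proper algebraic space over $k$. Let $f\colon X\to S$ be a flat projective morphism whose geometric fibers are connected semi-log canonical varieties of dimension $n\geq1$. Assume that they have normal crossings in codimension one, which is automatic if $p\neq2$. Assume also that $\cL=\omega_{X/S}^{[r]}$ is an $f$-ample line bundle.

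Replacing $r$ by a multiple, we arrange that $\cL$ is $f$-very ample, and that for all $m\geq1$ the higher direct images of $\cL^m$ vanish and $\Sym^m f_*\cL\to f_*\cL^m$ is surjective. Then $\cE_m=f_*\cL^m$ is a vector bundle whose formation commutes with base change. Let $r_m$ be its rank.
\end{setup}

Up to a positive multiple, the \emph{CM line bundle} is
\[
\lambda=\bigotimes_{i=0}^{n+1}(\det\cE_{i+1})^{(-1)^{n+1-i}\binom{n+1}{i}} .
\]
For a smooth projective curve $T\to S$, Riemann--Roch gives $\deg\lambda|_T=(\cL|_{X_T})^{n+1}$. Recall that a vector bundle on $S$ is nef if, for every such $T\to S$, all quotient line bundles of its pullback have nonnegative degree.

We will use Fujita's vanishing theorem \cite{Fuj83}. It says that for an ample line bundle $\mathcal{A}$ and a coherent sheaf $\mathcal{F}$ on a projective scheme over $k$, there is $m_0$ such that $H^i(\mathcal{F}\otimes\mathcal{A}^{m_0}\otimes\mathcal{N})=0$ for all $i>0$ and all nef line bundles $\mathcal{N}$. The idea of combining this theorem with the relative trace is due to Patakfalvi \cite{Pat14}. In our situation the trace is surjective only in codimension one, and we recover $\cE_1$ from its image by using the $S_2$ property.

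\begin{proposition}\label{prop.twist}
In the context of Setup \ref{setup.stable}, set $b=r_1+(3n+7)r_{n+2}r_{n+3}$. Then $\lambda$, $\cE_m^\vee\otimes\lambda^m$ for $m\geq1$, and $\cE_1\otimes\lambda^b$ are all nef.
\end{proposition}

\begin{proof}
Fix a smooth projective curve $T\to S$, and replace $f$ by its pullback to $T$. This family satisfies Setup \ref{setup.family} with $\Delta=0$. By Theorem \ref{thm.nef}, $\cL$ is nef, so $\Lambda=\deg\lambda=\cL^{n+1}$ is nonnegative.

Let $\mathcal{P}\subseteq\cE_m$ be a line bundle. Then $\cL^m\otimes f^*\mathcal{P}^{-1}$ has a section that is nonzero on some component $X'$ of $X$. Intersecting with $\cL^n$ gives
\[
\deg\mathcal{P}\cdot(\cL^n\cdot f^*t_0\cdot X')\leq m\,(\cL^{n+1}\cdot X')\leq m\Lambda,
\]
where $t_0\in T$ is any closed point. Hence $\deg\mathcal{P}\leq m\Lambda$. Since $T$ is arbitrary, $\cE_m^\vee\otimes\lambda^m$ is nef on $S$. In particular,
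\begin{equation}\label{eq.upper}
\text{every nonzero subsheaf of $F^{e*}\cE_m$ has slope at most $qm\Lambda$.}
\end{equation}

It remains to bound $\deg\cE_1$ from below. The line bundle $\mathcal{A}=\cL(f^*t_0)$ is ample, because $\cL$ is nef and $f$-ample. Apply Fujita's theorem to $\omega^{[0]},\dots,\omega^{[r-1]}$, and set $d=m_0+1$. For $j\gg0$ and every closed point $x\in T$, we get
\[
H^1\bigl(X,\omega^{[j]}\otimes f^*\cO_T(dt_0-x)\bigr)=0 .
\]
By the Leray spectral sequence, $(f_*\omega^{[j]})(dt_0)$ is globally generated for $j\gg0$.

Set $m=n+2$ and take $e\gg0$. Let $\cG\subseteq F^{e*}\cE_m$ and $\cG'\subseteq F^{e*}\cE_{m+1}$ be the images of the maps
\[
f_*\omega^{[1+q(ri-1)]}\longrightarrow F^{e*}\cE_i\qquad(i=m,\ m+1)
\]
induced by \eqref{eq.trace}. Then $\cG(dt_0)$ and $\cG'(dt_0)$ are globally generated, with $d$ independent of $e$. The $\cO_{X_e}$-linearity of the trace gives $F^{e*}\cE_1\cdot\cG\subseteq\cG'$.

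Let $\cL_e$ be the pullback of $\cL$ to $X_e$. We claim that $\cG$ generates $\cL_e^m$ outside a subset of codimension at least two. Let $\mathcal{F}=(F^e_{X/T})_*\omega^{[1+q(rm-1)]}$. For $1\leq i\leq n$, the $i$-th direct image of $\mathcal{F}\otimes\cL_e^{-i}$ on $T$ is $R^if_*\omega^{[1+q(r(m-i)-1)]}$, which vanishes by Serre's theorem. By Castelnuovo--Mumford regularity, $\mathcal{F}$ is globally generated relative to $T$. So $\cG$ generates $\cL_e^m$ wherever the trace $\mathcal{F}\to\cL_e^m$ is surjective.

Now a point of $X_e$ of codimension at most one is either a generic point of a fiber or a codimension-one point of the generic fiber. At such a point the geometric fiber is smooth or has normal crossings. It is therefore Gorenstein and $F$-pure there, and the trace is surjective. This proves the claim.

Consider the sequence
\[
0\longrightarrow F^{e*}\cE_1\longrightarrow\sHom(\cG,\cG')\xrightarrow{\ \partial\ }\sHom(\cG\otimes\cG,F^{e*}\cE_{2m+1}),
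\]
where $(\partial\psi)(g\otimes g')=g\,\psi(g')-g'\psi(g)$. It is exact. Indeed, if $\partial\psi=0$, then the quotients $\psi(g)/g$ glue to a section of $\cL_e$ on the locus where $\cG$ generates $\cL_e^m$. This section extends because $X_e$ is $S_2$.

By \eqref{eq.upper} and the global generation of $\cG'(dt_0)$, the slope of $\sHom(\cG,\cG')$ is at least $-d-qm\Lambda$. As $\cG(dt_0)$ is globally generated, the target of $\partial$ embeds in a direct sum of copies of $(F^{e*}\cE_{2m+1})(2dt_0)$. The image of $\partial$, if nonzero, therefore has slope at most $2d+q(2m+1)\Lambda$. Both $\sHom(\cG,\cG')$ and this image have rank at most $r_mr_{m+1}$, so
\[
q\deg\cE_1\geq-r_mr_{m+1}\bigl(3d+q(3m+1)\Lambda\bigr).
\]
Letting $e\to\infty$ gives $\deg\cE_1\geq-(3n+7)r_{n+2}r_{n+3}\Lambda$.

Finally, the kernel of a surjection from $\cE_1$ onto a line bundle has degree at most $r_1\Lambda$, by \eqref{eq.upper}. The quotient thus has degree at least $-b\Lambda$. As $b$ does not depend on $T$, the bundle $\cE_1\otimes\lambda^b$ is nef on $S$.
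\end{proof}

We recall Koll\'ar's ampleness lemma \cite[3.9]{Kol90} in the following form, which is valid in every characteristic. Let $V$ be a nef vector bundle of rank $N$ on a proper algebraic space over $k$, and let $\Sym^dV\to Q$ be a surjection onto a vector bundle. The kernel at a closed point determines a $\mathrm{PGL}_N(k)$-orbit in a Grassmannian. If these orbits have finite stabilizers, and each comes from only finitely many closed points, then $\det Q$ is ample.

\begin{theorem}\label{thm.ample}
In the context of Setup \ref{setup.stable}, $\lambda$ is nef. If every closed fiber of $f$ has finitely many automorphisms and is isomorphic to only finitely many other closed fibers, then $\lambda$ is ample.
\end{theorem}

\begin{proof}
Nefness is part of Proposition \ref{prop.twist}. Choose $d$ such that every fiber, embedded by $\cL$, is cut out by forms of degree $d$. Apply the ampleness lemma to the nef bundle $V=\cE_1\otimes\lambda^b$ and the quotient $Q=\cE_d\otimes\lambda^{bd}$. The kernel at a point determines the embedded fiber, and its stabilizer injects into the automorphism group of that fiber. The hypotheses of the lemma therefore hold, and $\det\cE_d\otimes\lambda^{bdr_d}$ is ample.

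By Proposition \ref{prop.twist}, $(\det\cE_d)^{-1}\otimes\lambda^{dr_d}$ is nef. The tensor product of these two line bundles is $\lambda^{(b+1)dr_d}$, so $\lambda$ is ample.
\end{proof}

Two questions remain open in this setting.

\begin{question}
In Setup \ref{setup.stable}, is $\cE_m$ itself nef for sufficiently divisible $m$? By \cite{Pat14}, this holds for sharply $F$-pure fibers when the index is prime to $p$.
\end{question}

\begin{question}
What happens to Theorem \ref{thm.ample} in characteristic two if inseparable nodes are allowed? Theorem \ref{thm.nef} still applies, so $\lambda$ is nef, but the trace need not be surjective in codimension one.
\end{question}

\end{document}
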